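# The critical window in Turán's theorem for random graphs, and the threshold for every edge-critical graph

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $H$ be a fixed graph with $v$ vertices, $h$ edges and $\chi(H)=r+1\ge3$. An edge $f$ is *critical* if $\chi(H-f)=r$. We always assume that $H$ has a critical edge. Let $t(G)$ and $b(G)$ be the largest sizes of an $H$-free and of an $r$-partite subgraph of $G$. Call $G$ *$H$-Simonovits* if every largest $H$-free subgraph of $G$ is $r$-partite. Put
$$m_2=\max\Big\{\frac{e_J-1}{v_J-2}:J\subseteq H,\ e_J\ge2\Big\}.$$
A subgraph attaining this maximum is *dense*. The graph $H$ is *strictly 2-balanced* if it is its own only dense subgraph; cliques and odd cycles are examples.

Add one edge to the complete $r$-partite graph with parts of size $m$. The result contains $(\pi_H+O(1/m))m^{v-2}$ copies of $H$, for a constant $\pi_H>0$. For cliques, $\pi_H=1$. Define
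$$\lambda=\pi_H(n/r)^{v-2}p^{h-1},\qquad \mu=\frac{n^2p}{2r}\,e^{-\lambda}.$$

### Previous results

Following Babai, Simonovits and Spencer [2] and Brightwell, Panagiotou and Steger [3], DeMarco and Kahn [5, 6] treated cliques. They proved that $G_{n,p}$ is $H$-Simonovits with high probability (whp) when $p\ge Cn^{-1/m_2}(\log n)^{1/(h-1)}$.

The best previous result is the sharp threshold for strictly 2-balanced $H$.

- Hoshen and Samotij [7] proved that $G_{n,p}$ is whp $H$-Simonovits if $\lambda\ge(2-1/m_2+\varepsilon)\log n$.
- Hoshen, Samotij and Zhukovskii [8] proved that whp it is not, if $np\to\infty$ and $\lambda\le(2-1/m_2-\varepsilon)\log n$.

These results do not describe the transition itself. The case where $H$ is not strictly 2-balanced is covered by Conjecture 13.1 of [6] and is posed as an open problem in [8].

### New results

We first determine the limiting probabilities at every density.

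**Theorem 1.** Let $H$ be strictly 2-balanced, let $np\to\infty$, and let $G=G_{n,p}$.

(a) We have
$$\Pr(t(G)=b(G))=e^{-\mu}+o(1),\qquad \Pr(G\text{ is $H$-Simonovits})=e^{-(1+\lambda)\mu}+o(1).$$

(b) If $\mu\to a<\infty$, then $t(G)-b(G)$ converges in distribution to $\mathrm{Poisson}(a)$.

(c) If $\mu\to\infty$ and $\lambda=\Omega(\log n)$, then whp $(1-o(1))\mu\le t(G)-b(G)\le n^{o(1)}\mu$. There is $\varepsilon_0=\varepsilon_0(H)>0$ such that, if also $\mu\le n^{\varepsilon_0}$, then whp $t(G)-b(G)=(1+o(1))\mu$.

Thus the two forms of the DeMarco–Kahn theorem have different critical windows. For triangles:

- If $np^2=3\log n+\log\log n+x$, then $\Pr(t=b)\to\exp(-\frac{\sqrt3}{4}e^{-x/2})$.
- If $np^2=3\log n+3\log\log n+x$, then the probability that every largest triangle-free subgraph is bipartite tends to $\exp(-\frac{3\sqrt3}{8}e^{-x/2})$.

Next we determine the order of the threshold with no balance assumption. With the convention $\max\emptyset=0$, put
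$$\gamma=\min_{f\text{ critical}}\ \max\Big\{\frac1{e_J-1}:J\text{ dense},\ f\in J\Big\},\qquad p_H=n^{-1/m_2}(\log n)^{\gamma}.$$

**Theorem 2.** For every $H$ with a critical edge there are $c,C>0$ such that:

(a) if $p\ge Cp_H$, then whp $G_{n,p}$ is $H$-Simonovits;

(b) if $1/n\ll p\le cp_H$, then whp $t(G_{n,p})>b(G_{n,p})$.

Conjecture 13.1 of [6] says that the threshold for $t=b$ is at most a constant times the threshold for the property "every edge is critical in some copy of $H$".

**Corollary 3.** This conjecture holds for $H$ if and only if every critical edge of $H$ lies in a dense subgraph. For example, it fails for a triangle and a $K_{4,4}$ sharing one vertex.

The main tool is Theorem 4, a Janson inequality valid simultaneously for all near-maximum cuts. Its proof builds on the rigidity and correlation ideas of [6], themselves inspired by [3], and on an edge-switching step from [8]. It replaces the long switching processes of [6, 7] by a one-step recursion. The case division and sparsification in Section 4 follow [7]. We do not use the threshold theorems of [5–8].

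## 2. Notation and tools

We identify graphs on $[n]$ with their edge sets. Write $G=G_{n,p}$, $N=\binom n2$ and $\hat p=p/(1-p)$.

A *cut* is a map $\sigma:[n]\to[r]$. Let $\operatorname{int}\sigma$ be its set of monochromatic pairs and $\operatorname{ext}\sigma$ the set of pairs it separates. It is *$\delta$-balanced* if every colour class has size $(1/r\pm\delta)n$. For a family $\mathcal C$ of cuts, put
$$b_{\mathcal C}=\max_{\sigma\in\mathcal C}|G\cap\operatorname{ext}\sigma|,\qquad \operatorname{def}_{\mathcal C}(\sigma)=b_{\mathcal C}-|G\cap\operatorname{ext}\sigma|.$$
When $\mathcal C$ consists of all cuts, we omit it and call $\operatorname{def}(\sigma)$ the *deficit*. Changing one pair of $G$ changes a deficit by at most one.

If $np\to\infty$, Chernoff's bound shows that with probability at least $1-e^{-n}$,
$$|G\cap\operatorname{ext}\sigma|=p|\operatorname{ext}\sigma|+o(n^2p)\quad\text{for all cuts }\sigma.\tag{1}$$
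For a fixed edge set $A$ and a set of graphs $\mathcal E$,
$$\Pr(A\subseteq G,\ G\setminus A\in\mathcal E)=\hat p^{|A|}\Pr(A\cap G=\emptyset,\ G\in\mathcal E).\tag{2}$$
If $p\ge Cn^{-1/m_2}$ with $C\ge1$ fixed and $n$ large, then every $J\subseteq H$ with an edge satisfies
$$n^{v_J}p^{e_J}\ge n^2p,\qquad\text{and}\qquad n^{v_J}p^{e_J}\ge Cn^2p\ \text{ if }v_J\ge3.\tag{3}$$
If $H$ is strictly 2-balanced, it is connected and has minimum degree at least two. If also $\lambda=\Theta(\log n)$, then for some $c_0=c_0(H)>0$,
$$n^{v-v_J}p^{h-e_J}\le n^{-c_0}\quad\text{for all }J\subsetneq H\text{ with }v_J\ge3.\tag{4}$$

We use the inequalities of Janson, Efron–Stein and Harris. The last is used in the following form: an event preserved by adding pairs of $X$ is negatively correlated with a decreasing event determined by $G\cap X$. We also use four known results.

**(T1)** ([4, 10]; see [7, Theorem 1.3].) For each $\beta>0$ there is $C$ such that, if $p\ge Cn^{-1/m_2}$, then whp every largest $H$-free subgraph of $G$ can be made $r$-partite by deleting at most $\beta n^2p$ edges.

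**(T2)** ([1]; see [7, Theorem 1.6].) For some $\varepsilon_H>0$, every large $n$-vertex graph of minimum degree at least $(1-\varepsilon_H)n$ is $H$-Simonovits. Hence we may assume $p\le p_0$ for a constant $p_0=p_0(H)<1$.

**(T3)** ([9, Theorem 5.2].) If $np\ge\log n$, then whp the adjacency matrix $\mathbf A$ of $G$ satisfies $\|\mathbf A-p\mathbf 1\mathbf 1^{T}\|=O(\sqrt{np})$.

**(T4)** ([8, Corollary 2.2].) Let $0<\alpha<1/(r^2+r)$ and $1\le m\le N/2$. With probability
$$1-O_r\big(\alpha^{-1}\big((d+1)(n/m)^{1/2}+(n/m)^{1/4}\big)\big),$$
the uniform random graph with $m$ edges has $r$ disjoint sets of at least $(1/r-\alpha)n$ vertices, each monochromatic in every cut of deficit at most $d$.

## 3. Janson's inequality at near-maximum cuts

Let $(A_i)$ be an indexed family of nonempty sets of at most $h$ pairs. Declare each index *active* with probability $\rho$, independently of everything else. For $X\subseteq K_n$, let $\nu(X)$ be the largest number of pairwise disjoint active members inside $X$. Put
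$$w(X)=\rho\sum_{A_i\subseteq X}p^{|A_i|},\qquad \Delta=\rho^2\sum_{i\ne j,\ A_i\cap A_j\ne\emptyset}p^{|A_i\cup A_j|}.$$
Let $\mathcal C_0$ be a family of $\delta$-balanced cuts that all agree on a set $W$. Call $X$ *admissible* if $X=\operatorname{ext}\sigma\cap\binom S2$ for some $\sigma\in\mathcal C_0$ and some $S\supseteq W$ with $|S|\ge(1-\alpha)n$.

**Theorem 4.** Given $r,h$, $B\ge1$ and $\alpha,\varepsilon,p_0\in(0,1)$, the following holds for every sufficiently small $\delta>0$ and all large $n$. Suppose that $(\log n)^2/n\le p\le p_0$, that $1/\delta\le M\le\delta n^2p$, and that
$$w(K_n)\le BM,\qquad \Delta\le\delta M,\qquad w(X)\ge M\ \text{ for all admissible }X.$$
Then
$$\Pr\big(\exists\sigma\in\mathcal C_0:\ \operatorname{def}(\sigma)\le\delta M,\ \nu(G\cap\operatorname{ext}\sigma)\le\delta M\big)\le e^{-(1-\varepsilon)M}.$$

**Proof.** *Step 0: a fixed admissible set.* Let $X$ be admissible. If $\nu(G\cap X)\le2\kappa M$, then some set of at most $2h\kappa M$ edges meets every active member in $G\cap X$. Delete each edge of $G$ independently with probability $\theta$. With probability at least $\theta^{2h\kappa M}$, this whole set is deleted. Janson's inequality for the thinned graph therefore gives
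$$\Pr(\nu(G\cap X)\le2\kappa M)\le\theta^{-2h\kappa M}e^{-(1-\theta)^hM+\delta M}\le\xi:=e^{-(1-\varepsilon/2)M},\tag{5}$$
where we choose $\theta$, then $\kappa$, then $\delta$ small.

For $\mathcal C\subseteq\mathcal C_0$, let $\mathcal A_d(\mathcal C)$ be the event that there is a *witness*: a cut $\sigma\in\mathcal C$ with $\operatorname{def}_{\mathcal C}(\sigma)\le d$ and $\nu(G\cap\operatorname{ext}\sigma)\le\kappa M$. Put
$$a_d=\max_{\mathcal C\subseteq\mathcal C_0}\Pr(\mathcal A_d(\mathcal C)),\qquad a_{-1}=0.$$
We will prove, for a constant $C_*\ge1$ independent of $\delta$, that
$$a_d\le C_*(a_{d-1}+\xi).\tag{6}$$
This gives $a_d\le(2C_*)^{d+1}\xi$. Taking $d=\lfloor\delta M\rfloor$, so that $d+1\le2\delta M$, proves the theorem for small $\delta\le\kappa$.

Fix $\mathcal C$ attaining $a_d$ and write $\mathcal A=\mathcal A_d(\mathcal C)$. Choose a witness $\sigma$ for each outcome in $\mathcal A$.

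Let $\delta_0=\delta_0(r,h,\alpha,p_0)$ be small. Call $G$ *regular* if $\big||G\cap T|-p|T|\big|\le\delta_0pN$ for every vertex-disjoint union of cliques $T$. There are at most $n^n$ such $T$. By Chernoff's bound, $G$ is irregular with probability $e^{-\Omega(\delta_0^2n^2p)}$. This is at most $\xi$ for small $\delta\le\delta_0$.

*Step 1: many pairs are never separated.* For $j\ge0$, let $E_j$ be the set of pairs that are monochromatic in every cut of $\mathcal C$ with $\operatorname{def}_{\mathcal C}\le j$. On $\mathcal A$, put $E_{-1}=\operatorname{int}\sigma$ and $T_j=E_j\cap\operatorname{int}\sigma$. All these sets are disjoint unions of cliques. Let $y_j=\mathbb E[1_{\mathcal A}|E_j|]/N$.

If $f\in E_j\setminus T_j$, then $\sigma$ separates $f$ but no largest cut of $\mathcal C$ does. So $\mathcal A_{d-1}$ holds for the family of cuts in $\mathcal C$ that separate $f$. Summing over $f$ gives
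$$\mathbb E[1_{\mathcal A}|T_j|]\ge N(y_j-a_{d-1}).\tag{7}$$

Now let $f\in G\cap T_j$. Then $\sigma$ is still a witness in $G-f$. If deleting $f$ lowers $b_{\mathcal C}$, then $G-f$ satisfies $\mathcal A_{d-1}(\mathcal C)$. Otherwise $f\in E_{j+1}(G-f)$. Indeed, a cut separating $f$ with $\operatorname{def}_{\mathcal C}\le j+1$ in $G-f$ would have $\operatorname{def}_{\mathcal C}\le j$ in $G$, which is impossible. By (2),
$$\mathbb E[1_{\mathcal A}|G\cap T_j|]\le\hat p\big(\mathbb E[1_{\mathcal A}|E_{j+1}\setminus G|]+Na_{d-1}\big).$$
Apply regularity on both sides, use (7), and divide by $pN$. We obtain
$$y_{j+1}\ge y_j-\frac{2}{1-p_0}(\delta_0a_d+a_{d-1}+\xi).$$
Convexity gives $y_{-1}\ge(1/r-\delta_0)a_d$. Hence
$$y_h\ge a_d/r-O_{h,p_0}(\delta_0a_d+a_{d-1}+\xi).\tag{8}$$

*Step 2: fixing the colours of $r$ vertices.* Every clique of $E_h$ has at most $(1/r+\delta_0)n$ vertices. Call a vertex *good* if its clique has at least $(1-\alpha)n/r$ vertices. If $\ell$ vertices are not good, summing degrees gives
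$$|E_h|/N\le1/r+\delta_0-\alpha\ell/(rn).$$
Let $\mathcal B=\mathcal A\cap\{\ell\le n/(4r)\}$. Then
$$y_h\le(1/r+\delta_0)a_d-\frac{\alpha}{4r^2}\Pr(\mathcal A\setminus\mathcal B).$$
For small $\delta_0$, comparison with (8) yields
$$a_d\le2\Pr(\mathcal B)+O(a_{d-1}+\xi).\tag{9}$$

On $\mathcal B$, each colour class of $\sigma$ has at least $n/(2r)$ good vertices. By averaging, there are fixed vertices $u_1,\dots,u_r$ such that the event
$$\mathcal B'=\mathcal B\cap\{u_i\text{ is good and }\sigma(u_i)=i\text{ for all }i\}$$
has probability at least $(2r)^{-r}\Pr(\mathcal B)$. Let $\mathcal C'$ consist of the cuts in $\mathcal C$ that give each $u_i$ colour $i$.

The part of $\mathcal B'$ on which $b_{\mathcal C'}<b_{\mathcal C}$ lies in $\mathcal A_{d-1}(\mathcal C')$. It has probability at most $a_{d-1}$.

Let $\mathcal M(G)$ be the set of cuts in $\mathcal C'$ with $\operatorname{def}_{\mathcal C'}\le h$. Let $S(G)$ be the set of vertices on which they all agree, and $X(G)$ the set of pairs in $S(G)$ that they separate. On the rest of $\mathcal B'$ we have $b_{\mathcal C'}=b_{\mathcal C}$. There the $E_h$-cliques of $u_1,\dots,u_r$ are distinct and lie in $S(G)$, as does $W$. So $X(G)$ is admissible.

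*Step 3: correlation.* Adding a pair of $X(G)$ to $G$ does not change $\mathcal M(G)$. Thus the event $\{X(G)=X\}$ is preserved by adding pairs of $X$. It is also independent of the active indices. Apply Harris's inequality and (5), and sum over $X$:
$$\Pr\big(X(G)\text{ is admissible and }\nu(G\cap X(G))\le2\kappa M\big)\le\xi.$$

*Step 4: deleting a member.* Let $\mathcal B''$ be the part of $\mathcal B'$ not yet bounded. On it, more than $\kappa M$ active members $A_i$ lie in $G\cap X(G)$ but not in $\operatorname{ext}\sigma$.

Deleting such an $A_i$ lowers every cut of $\mathcal M(G)$ by $|A_i|\le h$. All other cuts of $\mathcal C'$ have size less than $b_{\mathcal C'}-h$. So $b_{\mathcal C'}$ drops by exactly $|A_i|$, while the size of $\sigma$ drops by less. Hence $G\setminus A_i$ satisfies $\mathcal A_{d-1}(\mathcal C')$. This last property does not depend on whether $i$ is active, so (2) gives
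$$\kappa M\Pr(\mathcal B'')\le\sum_i\rho\,\hat p^{|A_i|}a_{d-1}\le(1-p_0)^{-h}BM\,a_{d-1}.$$
Altogether $\Pr(\mathcal B')=O(a_{d-1}+\xi)$, and (9) gives (6). ∎

**Rescaling.** Let $w_0$ and $\Delta_0$ be the values of $w(K_n)$ and $\Delta$ at $\rho=1$. The three hypotheses on $w$ and $\Delta$ may be replaced by the following, evaluated at $\rho=1$:
$$w(X)\ge w_0/B\ \text{ for all admissible }X,\qquad \frac{w_0+\Delta_0}{w_0^2}\le\frac{\delta}{B^2M}.\tag{10}$$
Indeed, $\rho=BM/w_0$ is then at most 1 and satisfies the original hypotheses. Making all indices active only increases $\nu$.

## 4. Largest $H$-free subgraphs have few internal edges

Put $\Lambda=n^{v-2}p^{h-1}$. Let $Q$ be a graph with $q$ edges and maximum degree $d_Q$. Let $\mathcal F_Q$ be the family of sets $K-f$, indexed by pairs $(f,K)$, where $K$ is a copy of $H$ in $K_n$ and $f\in K$ is the only edge of $Q$ inside $V(K)$.

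**Lemma 5.** Let $p\ge n^{-1/m_2}$ and fix a member $A=K-f$ of $\mathcal F_Q$. Sum $p^{|A'\setminus A|}$ over the members $A'=K'-f'$ that meet $A$.

- The terms with $f'\ne f$ contribute $O(\Lambda d_Q/(np))$.
- The terms with $f'=f$ and a given intersection $J=K\cap K'$ contribute $O(n^{v-v_J}p^{h-e_J})$.

**Proof.** The second claim is immediate. For the first, fix $J=A\cap A'$, viewed as a graph without isolated vertices. At most one end of $f'$ lies in $V(J)$. Since $q\le nd_Q$, there are $O(d_Qn^{v-1-v_J})$ choices of $(f',K')$. Each contributes $p^{h-1-e_J}$. Now use (3). ∎

**Proposition 6.**

(i) If $p\ge Cp_H$ with $C$ large, then whp $G$ is $H$-Simonovits.

(ii) Let $H$ be strictly 2-balanced, let $\lambda=\Theta(\log n)$, and fix $\varepsilon>0$. Then whp every largest $H$-free subgraph of $G$ can be made $r$-partite by deleting at most $n^\varepsilon(1+\mu)$ edges.

Part (i) is Theorem 2(a).

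**Proof.** We choose constants in the order $R,\eta,R',\beta,C$.

Let $F$ be a largest $H$-free subgraph of $G$, and let $\sigma$ be a maximum cut of $F$. Put
$$I=F\cap\operatorname{int}\sigma,\qquad L=(G\setminus F)\cap\operatorname{ext}\sigma,\qquad m=|I|.$$
Then
$$0\le t(G)-b(G)=|I|-|L|-\operatorname{def}(\sigma).\tag{11}$$
By (T1) we may assume $m\le\beta n^2p$. By (1) and (11), $\sigma$ is then $O(\sqrt\beta)$-balanced. We may also assume that $G$ has maximum degree at most $2np$.

Suppose that $m\ge1$ in (i), or that $m>n^\varepsilon(1+\mu)$ in (ii). Let $Z$ be the set of vertices of $I$-degree greater than $\eta np$.

**Case 1: at least $m/2$ edges of $I$ avoid $Z$.**

By Vizing's theorem, these edges split into $s=\lfloor\eta np\rfloor+1$ matchings. The $\lceil2Rs/\log n\rceil$ largest matchings together contain a graph $Q$ with
$$q=\lceil Rm/\log n\rceil,\qquad d_Q\le3R\eta np/\log n.\tag{12}$$
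Every member of $\mathcal F_Q$ inside $G\cap\operatorname{ext}\sigma$ meets $L$. So in $G\setminus Q$, both $\operatorname{def}(\sigma)$ and $\nu(G\cap\operatorname{ext}\sigma)$ are at most $m\le q\log n/R$.

We now take a union bound. Fix a graph $Q$ with the degree bound in (12). Fix also one of the at most $r^q$ colourings of $W=V(Q)$ that make every edge of $Q$ monochromatic. Let $\mathcal C_0$ be the set of its $\delta$-balanced extensions.

The condition that $V(K)$ contain no second edge of $Q$ excludes only $o(qn^{v-2})$ indices, because $d_Q=o(n)$. We will take $M=\Theta(q\log n)$. Then $q\log n/R\le\delta M$ for large $R$, and $M=O(R\eta n^2p)\le\delta n^2p$ for small $\eta$.

*For (i),* let $f_0$ be a critical edge attaining the minimum in the definition of $\gamma$. Every $J\subseteq H$ containing $f_0$ and another edge satisfies
$$n^{v_J-2}p^{e_J-1}\ge C\log n.$$
For dense $J$ this holds because $(e_J-1)\gamma\ge1$. For other $J$ the left side is at least $n^{\Omega(1)}$.

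Keep only the indices $(f,K)$ in which $f$ plays the role of $f_0$. Take $\alpha=1/(4r)$ and $M=6q\log n$. The graph $H-f_0$ has a proper $r$-colouring, and the ends of $f_0$ have the same colour in it. So both $w_0$ and $w(X)$, for admissible $X$, are $\Theta(q\Lambda)$. Lemma 5 gives
$$\frac{w_0+\Delta_0}{w_0^2}=O\Big(\frac{R\eta+1/C}{q\log n}\Big).$$
Thus (10) holds for small $\eta$ and large $C$. By (2) and Theorem 4 with error parameter $1/2$, Case 1 has probability at most
$$\sum_{q\ge1}(n^2r\hat p)^qn^{-3q}=o(1).$$

*For (ii),* choose a small constant $\varepsilon'>0$ with $e^{2\varepsilon'\lambda}\le n^{\varepsilon/2}$. Use all of $\mathcal F_Q$, with $\rho=1$ and $M=(1-\varepsilon')q\lambda$. For small $\alpha$ and $\delta$, the definition of $\pi_H$ gives $w(X)\ge M$ for all admissible $X$. Also $w(K_n)=O(M)$. Lemma 5 and (4) give $\Delta=O(R\eta+n^{-c_0})M\le\delta M$.

By (2) and Theorem 4 with error parameter $\varepsilon'$, the union bound for a given $q$ is at most
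$$\binom Nq(r\hat p)^qe^{-(1-2\varepsilon')q\lambda}\le\Big(\frac{O(\mu)\,n^{\varepsilon/2}}{q}\Big)^q.$$
The sum over $q\ge n^\varepsilon(1+\mu)/\log n$ is $o(1)$.

**Case 2: at least $m/2$ edges of $I$ meet $Z$.**

Put $k=|Z|$. Then $m\le4knp$ and $1\le k\le2\beta n/\eta$. Let $Q$ consist of all edges of $F$ that meet $Z$, so $|Q|\le2knp$. Since $\sigma$ is a maximum cut of $F$, each vertex of $Z$ has at least $\eta np$ $Q$-neighbours of every colour.

On the event in (T3), we have for $0\le j\le v$
$$\sum_{x,x'\in Z}|N_Q(x)\cap N_Q(x')|^j=O\big(k^2(np^2)^j+k(np)^j\big).\tag{13}$$
This is trivial for $j=0$. For $j=1$, the sum is at most $\|\mathbf A\mathbf 1_Z\|^2=O(k^2np^2+knp)$. For $j\ge2$, write the vector of codegrees with $x$ as $\mathbf A\mathbf 1_{N_G(x)}=p\deg_G(x)\mathbf 1+y$. Then $\|y\|_j\le\|y\|_2=O(np)$, and (13) follows.

Now fix $Z$, $Q$ and a colouring of $W=V(Q)$ satisfying these degree conditions and (13). Let $\mathcal C_0$ be the set of $\delta$-balanced extensions of the colouring.

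Let $z$ be an end of a critical edge of $H$, and let $s$ be its degree. Index a family by the injections $\psi:V(H)\to[n]$ that send $z$ into $Z$ and the edges at $z$ into $Q$. The member indexed by $\psi$ is the edge set $\psi(H-z)$. Take $\alpha=1/(4r)$. Since $H-z$ is $r$-colourable, both $w_0$ and $w(X)$, for admissible $X$, are $\Theta_\eta(kn^{v-1}p^h)$.

Let $n_T$ be the number of members containing a nonempty edge set $T$. Then
$$w_0+\Delta_0\le\sum_Tp^{2(h-s)-|T|}n_T^2.$$
Split $n_T$ according to the boundedly many ways in which $T$ can be the image of a subgraph $J\subseteq H-z$ without isolated vertices. By Cauchy–Schwarz, up to a constant factor it suffices to count pairs $\psi,\psi'$ that agree on $V(J)$. If $J$ contains $j$ neighbours of $z$, then by (13) the number of such pairs is
$$O\Big(\big(k^2(np^2)^j+k(np)^j\big)\,n^{v_J-j}\,\big(n^{v-1-v_J}p^{s-j}\big)^2\Big).$$
Therefore
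$$\frac{w_0+\Delta_0}{w_0^2}=O_\eta\Big(\sum_J\Big[\frac1{n^{v_J}p^{e_J}}+\frac1{kn^{v_J}p^{e_J+j}}\Big]\Big)=O_\eta\Big(\frac1{n^2p}+\frac1{Cknp}\Big).$$
In the last step we applied (3) to $J$, and to $J$ with $z$ and its $j$ edges added.

Take $M=R'knp$ with $R'$ large. For small $\beta$ and large $C$, we have (10) and $M\le\delta n^2p$. (In part (ii), $p\ge Cn^{-1/m_2}$ holds for every constant $C$.)

In $G\setminus Q$, the cut $\sigma$ has deficit at most $m+|Q|\le6knp\le\delta M$. Also $\nu\le|L|\le\delta M$, since every member inside $G\cap\operatorname{ext}\sigma$ meets $L$. For a given $Z$, the graph $Q$ lies among at most $kn$ pairs and has at most $r^{2|Q|}$ colourings. By (2) and Theorem 4 with error parameter $1/2$, Case 2 has probability at most
$$o(1)+\sum_{k\ge1}n^k(1+r^2\hat p)^{kn}e^{-R'knp/2}=o(1).\qquad∎$$

## 5. Proofs of Theorem 2(b) and Corollary 3

**Proof of Theorem 2(b).** We may pass to subsequences. First suppose $p\le n^{-1/m_2}/(5r)$, and let $J$ be dense. Whp $G$ has at most $(1+o(1))n^2p/(5r)$ copies of $J$. This follows from Markov's inequality if $p\ll n^{-1/m_2}$, and from Chebyshev's if $p=\Theta(n^{-1/m_2})$. Deleting an edge from each copy leaves an $H$-free graph. By (1), it has more than $b(G)$ edges.

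It remains to treat $\gamma>0$ and $n^{-1/m_2}/(5r)\le p\le cp_H$. For each critical edge $f$, choose a dense $J_f\ni f$ with $(e_{J_f}-1)\gamma\le1$. Then
$$n^{v_{J_f}-2}p^{e_{J_f}-1}\le c\log n.$$
Call a pair $g$ *safe* in a graph $G'$ if there is no critical $f$ for which $G'+g$ has a copy of $J_f$ with $g$ in the role of $f$. Adding a safe pair to an $r$-partite subgraph of $G'$ creates no copy of $H$. So it suffices to show that whp every cut has a monochromatic safe edge of $G$.

Put $\varepsilon=(1-1/m_2)/4$. Write $G=G_1\cup G_2$, where the $G_i$ are independent random graphs of densities $p_2=n^{2\varepsilon-1}$ and $p_1\sim p$. Let $Y$ count the $(r+1)$-sets all of whose pairs are safe in $G_1$. By Harris's inequality,
$$\mathbb EY\ge\tbinom n{r+1}e^{-O(c\log n)}\ge n^{r+1-\varepsilon}$$
for small $c$.

Let $R_g$ be the number of pairs whose safety differs in $G_1+g$ and $G_1-g$. Each such pair lies with $g$ in a copy of some $J_f$ whose other edges are in $G_1$. Summing over copies $K,K'$ of the graphs $J_f$ through $g$, we get
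$$\mathbb ER_g^2=O(p^{-2})\sum_{K,K'}p^{|K\cup K'|-1}=O(p^{-2}\log^2n).$$
Here we used $n^{v_J}p^{e_J}=\Omega(n^2p)$ for $J=K\cap K'$. The Efron–Stein inequality gives
$$\operatorname{Var}Y\le p\sum_gn^{2r-2}\,\mathbb ER_g^2=O(n^{2r}p^{-1}\log^2n)=o((\mathbb EY)^2).$$

So whp $Y\ge n^{r+1-\varepsilon}/2$. Every cut has a monochromatic pair in each $(r+1)$-set. Hence every cut has at least $n^{2-\varepsilon}/2$ monochromatic pairs that are safe in $G_1$. By Chernoff's bound and a union bound over the $r^n$ cuts, whp at least $n^{1+\varepsilon}/4$ of these lie in $G_2$, for every cut.

If one of these edges is unsafe in $G$, it lies in a copy of some $J_f$ with at least two edges in $G_2$. The expected number of such copies is $O(n^2p_2(p_2/p)\log n)=O(n\log n)$. So whp every cut retains a monochromatic safe edge. ∎

**Proof of Corollary 3.** Suppose $\gamma>0$. The proof above shows that at $p=cp_H$, whp some edge is critical in no copy of $H$. Together with Theorem 2(a), this proves the conjecture for $H$.

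Suppose $\gamma=0$, and take a critical edge $f_0$ lying in no dense subgraph. For some $\varepsilon>0$ and all $p\ge n^{-1/m_2-\varepsilon}$, every $J\ni f_0$ with $e_J\ge2$ has $n^{v_J-2}p^{e_J-1}\ge n^\varepsilon$. By Janson's inequality, whp every edge of $G$ plays the role of $f_0$ in a copy of $H$. By Theorem 2(b), the conjecture fails.

In the example, $K_{4,4}$ gives $m_2\ge5/2$. Let $f_0$ be the triangle edge avoiding the shared vertex. A subgraph $J\ni f_0$ with $s\in[1,8]$ vertices in the $K_{4,4}$ has $(e_J-1)/(v_J-2)\le s/4+2/s\le9/4$. So $\gamma=0$. ∎

## 6. An asymptotically exact local estimate

From now on, $H$ is strictly 2-balanced and $\lambda=\Theta(\log n)$. Fix a small $c_1=c_1(H)>0$ and put $D=\lfloor n^{c_1}\rfloor$. A cut is *near-maximum* if its deficit is at most $D$.

Write $G\in\mathcal R_d$ if there are $r$ sets of at least $(n-n^{1-c_1})/r$ vertices which, in every cut of deficit at most $d$, are monochromatic and have distinct colours. The maximal such sets are unique. Their union is the *core* $S_d(G)$. Put $S_d(G)=\emptyset$ if $G\notin\mathcal R_d$. If $G$ and $G'$ differ in at most $s$ pairs, then $S_{d+s}(G)\subseteq S_d(G')$.

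By (T4), applied conditionally on $|G|$, and by (1), we have $\Pr(G\notin\mathcal R_{6D})=O(n^{-c_1})$. By symmetry, every fixed vertex $x$ satisfies
$$\Pr(x\notin S_{6D}(G))=O(n^{-c_1}).\tag{14}$$
Symmetry and balance also show that a uniformly random maximum cut of $G$ colours any fixed bounded set asymptotically uniformly.

For $f\in G\cap\operatorname{int}\sigma$, a *$\sigma$-copy on $f$* is a copy $K\subseteq G$ of $H$ with $K\cap\operatorname{int}\sigma=\{f\}$.

Fix a graph $\Gamma$ on a bounded set $W\subseteq[n]$, and a set $Q\subseteq\Gamma$ of $q$ edges. Let $\mathcal P$ be a set of colourings $W\to[r]$, closed under permuting colours, in which every edge of $Q$ is monochromatic. Put $\phi=|\mathcal P|r^{-|W|}$. Say that $\sigma$ *realises* these data if $\Gamma\subseteq G$, $\sigma|_W\in\mathcal P$, and every $\sigma$-copy on an edge of $Q$ lies in $\Gamma$.

**Lemma 7.** Each of the following events has probability $(\phi+o(1))p^{|\Gamma|}e^{-q\lambda}$:

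- $G\in\mathcal R_{3D}$ and some near-maximum cut realises the data;
- $G\in\mathcal R_{3D}$ and every near-maximum cut realises the data.

**Proof.** Conditioning on $\Gamma\subseteq G$ replaces $G$ by $G\cup\Gamma$. We bound the first event from above and the second from below, for $G\cup\Gamma$.

Let $\mathcal F\subseteq\mathcal F_Q$ consist of the sets $K-f$ with $V(K)\cap W=f$, and take $\rho=1$. Lemma 5 and (4) give $\Delta=o(1)$.

Suppose that $\sigma$ is $n^{-c_1}$-balanced, $\sigma|_W\in\mathcal P$, and $S\supseteq W$ has at least $n-n^{1-c_1}$ vertices. Then
$$w\big(\operatorname{ext}\sigma\cap\tbinom S2\big)=(1+O(n^{-c_1}))q\lambda=q\lambda+o(1).\tag{15}$$
The same estimate holds with $\hat p$ in place of $p$ in the definition of $w$.

*Upper bound.* Put $d=D+|\Gamma|$. The first event for $G\cup\Gamma$ implies the following event $\mathcal U$: we have $G\in\mathcal R_{2d}$, and some $\sigma$ of deficit at most $d$ has $\sigma|_W\in\mathcal P$ and no member of $\mathcal F$ inside $G\cap\operatorname{ext}\sigma$.

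For vertices $u_1,\dots,u_r\notin W$, let $\mathcal U'$ be the event that $\mathcal U$ holds and the $u_i$ lie in distinct classes of $S_{2d}(G)$. By averaging, we can fix the $u_i$ so that
$$\Pr(\mathcal U')\ge(r!\,r^{-r}-o(1))\Pr(\mathcal U).$$
For $\tau\in\mathcal P$, let $\mathcal C_\tau$ be the family of cuts that extend $\tau$ and give each $u_i$ colour $i$. Let $\mathcal M_\tau$ be the set of its cuts with $\operatorname{def}_{\mathcal C_\tau}\le d$.

On $\mathcal U'$, permute the colours of $\sigma$ so that it lies in some $\mathcal C_\tau$. For this $\tau$:

1. $b(G)-b_{\mathcal C_\tau}\le d$;
2. the cuts in $\mathcal M_\tau$ are $n^{-c_1}$-balanced and agree on $W\cup S_{2d}(G)$, a set of at least $n-n^{1-c_1}$ vertices;
3. if $X$ is the set of pairs separated by all these cuts, then $G\cap X$ contains no member of $\mathcal F$.

For each fixed $\mathcal M$, the event $\{b(G)-b_{\mathcal C_\tau}\le d,\ \mathcal M_\tau=\mathcal M\}$ is preserved by adding pairs of the corresponding $X$. Apply Harris's inequality, Janson's inequality and (15), and sum over $\mathcal M$:
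$$\Pr(\mathcal U')\le e^{-q\lambda+o(1)}\sum_{\tau\in\mathcal P}\Pr\big(b(G)-b_{\mathcal C_\tau}\le d\big).$$
By (14), whp all cuts of deficit at most $d$ induce the same partition of $W\cup\{u_1,\dots,u_r\}$. The prescribed colouring of this set uses all $r$ colours. Hence each probability in the sum is $r!\,r^{-r-|W|}+o(1)$. This gives $\Pr(\mathcal U)\le(\phi+o(1))e^{-q\lambda}$.

*Lower bound.* Let $\mathcal G$ be the event that all of the following hold:

1. $W\subseteq S_{5D}(G)$, and the maximum cuts restrict to members of $\mathcal P$;
2. the members of $\mathcal F$ inside $G$ are pairwise disjoint, number at most $\log^2n$, and have all their vertices in $S_{5D}(G)$;
3. every copy of $H$ in $G\cup\Gamma$ through an edge $f\in Q$ either lies in $\Gamma$ or meets $W$ only in $f$.

We claim that $\Pr(\mathcal G)=\phi+o(1)$. Condition 1 has this probability by (14). Condition 3 holds whp by (4) and Markov's inequality. The first two parts of condition 2 hold whp because $\Delta=o(1)$ and $w(K_n)=O(\log n)$. For its last part, the expected number of exceptions is
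$$\sum_{A\in\mathcal F}p^{|A|}\Pr\big(V(A)\not\subseteq S_{5D}(G\cup A)\big)\le\sum_{A\in\mathcal F}p^{|A|}\Pr\big(V(A)\not\subseteq S_{6D}(G)\big)=o(1).$$

For $G\in\mathcal G$, form $G^-$ by deleting every member of $\mathcal F$ inside $G$ whose pairs all cross the partition of the core. The graph $G^-\cup\Gamma$ differs from $G$ in at most $D$ pairs. It therefore lies in $\mathcal R_{3D}$, and its near-maximum cuts induce the original partition of $S_{5D}(G)$. By conditions 1–3, all these cuts realise the data.

Fix an image $G^-$ and a maximum cut $\sigma$ of it. In every preimage, $\sigma$ has deficit at most $D$. So $\sigma$ satisfies (15), and all the deleted members lie in $\operatorname{ext}\sigma$. These members are disjoint. Hence the total probability of the preimages is at most the probability of $G^-$ times
$$\prod_{A\in\mathcal F,\ A\subseteq\operatorname{ext}\sigma}(1+\hat p^{|A|})\le e^{q\lambda+o(1)}.$$
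Thus the set of images has probability at least $(\phi-o(1))e^{-q\lambda}$. ∎

There are finitely many isomorphism types of data of any bounded size. So the error in Lemma 7 is uniform in the sums below.

## 7. Proof of Theorem 1

By passing to subsequences, we may assume that $\lambda/\log n$ has a limit in $[0,\infty]$. The limits $0$ and $\infty$ are covered by Theorem 2. We therefore keep the assumption $\lambda=\Theta(\log n)$.

### 7.1 Counting defects

A *0-defect* of $\sigma$ is an edge of $G\cap\operatorname{int}\sigma$ with no $\sigma$-copy. A *1-defect* is a pair $(f,K)$ such that $K$ is the only $\sigma$-copy on $f$.

Let $Z_j$ count the objects that are $j$-defects of every near-maximum cut. Let $Z_j^+$ count those that are $j$-defects of some near-maximum cut. Set both to zero outside $\mathcal R_{3D}$. Put $\mu_0=\mu$ and $\mu_1=\lambda\mu$.

**Lemma 8.** For $j\in\{0,1\}$ we have $\mathbb EZ_j^+\sim\mu_j$. For each fixed $k$, the $k$th factorial moment of $Z_j$ is $(1+o(1))\mu_j^k$.

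**Proof.** Apply Lemma 7 with $\Gamma$ the union of $k$ potential defects and $Q$ the set of their root edges $f$. Distinct defects of one cut have distinct roots, so $q=k$.

In a uniformly random colouring, a fixed pair $f$ is monochromatic with probability $1/r$. Given this, the expected number of copies of $H$ in $K_n$ whose only monochromatic edge is $f$ is $(1+o(1))\pi_H(n/r)^{v-2}$. So the vertex-disjoint $k$-tuples contribute
$$(1+o(1))\big(Np\lambda^je^{-\lambda}/r\big)^k=(1+o(1))\mu_j^k.$$
For $k=1$ this also gives $\mathbb EZ_j^+$.

Every subgraph $J\subseteq H$ with a vertex has $n^{v_J}p^{e_J}\ge n$. Hence the tuples that are not vertex-disjoint contribute $O(\mu_j^k/n)$. ∎

If $\mu_j\to a<\infty$, it follows that $Z_j=Z_j^+$ whp and that $Z_j$ converges to $\mathrm{Poisson}(a)$. If $\mu_j\to\infty$, then both variables are $(1+o(1))\mu_j$ whp.

### 7.2 Two sparsity properties

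**Lemma 9.** There are $c_2,C_0>0$, depending only on $H$, such that whp the following holds. For every set $U$ with $|U|\le n^{c_2}$, at most $C_0|U|$ copies of $H$ in $G$ have three or more vertices in $U$.

**Proof.** Start from $U$. Repeatedly add the vertices of a copy that has at least three vertices in the current set but is not contained in it.

Put $s=\lceil4/c_0\rceil$. By (4), the expected number of ways to perform $s|U|$ steps is at most
$$\big(O(n^{c_2v})\,n^{-c_0}\big)^{s|U|}\le n^{-2|U|},$$
provided $c_2<c_0/(2v)$. By a union bound, whp every $U$ lies in a set $U'$ of size $O(|U|)$ that contains all the copies in question. Taking $|U|=3$ shows that each triple lies in $O(1)$ copies.

The probability that some $u$-set spans at least $\ell u$ edges is at most $(n(up)^\ell)^u$ for $\ell\ge2$. For small $c_2$ and a large constant $\ell$, the sum of this over $u\le n^{2c_2}$ is $o(1)$. So whp the vertices of every $U'$ can be ordered so that each has at most $2\ell$ later neighbours.

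A copy of $H$ in $U'$ contains its first vertex and two later neighbours of that vertex. There are $O(|U'|)$ such triples, each in $O(1)$ copies. ∎

Fix $\varepsilon_0<\frac13\min(c_0,c_1,c_2,1)$ and put $C_1=(3v+9)C_0$, where we take $C_0\ge1$. Call an edge of $G\cap\operatorname{int}\sigma$ *light* if it has at most $C_1$ $\sigma$-copies. A *chain* is a sequence of copies of $H$ in $G$ in which consecutive copies share an edge.

**Lemma 10.** If $\mu\le n^{\varepsilon_0}$, then whp every near-maximum cut $\sigma$ satisfies:

1. two $\sigma$-copies on the same light edge share no other edge;
2. no chain of at most four copies contains two light edges.

**Proof.** For a violation, let $Q$ be the one or two light edges involved. Let $\Gamma$ be the union of all their $\sigma$-copies, together with the chain in the second case. Then $\Gamma$ has bounded size. By Lemma 7, each isomorphism type of $(\Gamma,Q)$ contributes probability $O(n^{v_\Gamma}p^{e_\Gamma}e^{-|Q|\lambda})$.

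Build $\Gamma$ from one edge by adding copies of $H$, each sharing an edge with the current graph. By (3), each step multiplies $n^{v_\Gamma}p^{e_\Gamma}$ by $O(\log n)$. In the first case, begin with the two overlapping copies. By (4), the second of them contributes a factor at most $n^{-c_0}$.

The two failure probabilities are therefore at most $\mu n^{-c_0}\log^{O(1)}n$ and $\mu e^{-\lambda}\log^{O(1)}n$, apart from the $o(1)$ probability that $G\notin\mathcal R_{3D}$. Since $e^{-\lambda}=O(\mu/n)$, both tend to zero. ∎

### 7.3 Only defects matter

**Lemma 11.** If $\mu\le n^{\varepsilon_0}$, then whp $t(G)-b(G)\le Z_0^+$, and whp $Z_0^+=Z_1^+=0$ implies that $G$ is $H$-Simonovits.

**Proof.** Take any largest $H$-free subgraph $F$, with $\sigma,I,L$ as in (11). By Proposition 6(ii), whp $|I|\le n^{2\varepsilon_0}$ for every such $F$. So $\sigma$ is near-maximum. Assume also that $G\in\mathcal R_{3D}$ and that the conclusions of Lemmas 9 and 10 hold.

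Partition $I$ into $I_0,I_1,I_2,I_3$, according to whether the number of $\sigma$-copies on an edge is $0$, is $1$, lies in $[2,C_1]$, or exceeds $C_1$. The set $L$ meets every $\sigma$-copy on an edge of $I$. Let $L'$ consist of the edges of $L$ that lie in no $\sigma$-copy on an edge of $I_1$.

By Lemma 10, the $\sigma$-copies on light edges are pairwise edge-disjoint apart from their roots. Hence
$$|L|\ge|I_1|+|L'|,\qquad |L'|\ge2|I_2|.$$

We claim that also $|L'|\ge3|I_3|$. Suppose not. Then $I_3\ne\emptyset$, and $U=V(I_3\cup L')$ has at most $8|I_3|\le n^{c_2}$ vertices.

Fix $f\in I_3$. By part 2 of Lemma 10, at most one edge of $I_1$ has a $\sigma$-copy $K$ that shares an edge with a $\sigma$-copy on $f$. Since $f\notin K$, any $\sigma$-copy on $f$ sharing an edge with $K$ contains $f$ and a third vertex from $K$. By Lemma 9 applied to triples, there are at most $3vC_0$ such copies.

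So at least $9C_0$ of the $\sigma$-copies on $f$ meet $L'$. Each of them has at least three vertices in $U$. Different edges $f$ give different copies. This produces $9C_0|I_3|>C_0|U|$ copies, contradicting Lemma 9 and proving the claim.

Thus $|L'|\ge\max(2|I_2|,3|I_3|)\ge|I_2|+|I_3|$, and the last inequality is strict unless $I_2=I_3=\emptyset$. By (11),
$$t(G)-b(G)\le|I_0|\le Z_0^+.$$
If $Z_0^+=Z_1^+=0$, then $I_0=I_1=\emptyset$. A nonempty $I$ would then give $|L|>|I|$, contradicting (11). So $F$ is $r$-partite. ∎

### 7.4 Conclusion

Take the edges crossing a maximum cut of $G$, and add all edges counted by $Z_0$. Every copy of $H$ in this graph contains at least two added edges. By Lemma 7, with $\Gamma$ the copy and $Q$ those two edges, the expected number of such copies is
$$O(n^vp^he^{-2\lambda})=O(\mu\lambda e^{-\lambda})=o(\mu).$$
Deleting one edge from each gives $t(G)-b(G)\ge Z_0-Y$, where $Y$ is a nonnegative integer variable with $\mathbb EY=o(\mu)$. Together with Lemmas 8 and 11 and Proposition 6(ii), this proves (b) and (c). The first formula in (a) follows by passing to subsequences on which $\mu$ has a limit in $[0,\infty]$.

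For the second formula, we show that $Z_1>0$ implies that $G$ is not $H$-Simonovits. Let $(f,K)$ be counted by $Z_1$, let $\sigma$ be a maximum cut, and take $g\in K-f$. The graph
$$F=(G\cap\operatorname{ext}\sigma)+f-g$$
is $H$-free and has $b(G)$ edges. If it were $r$-partite, some maximum cut would separate $f$, contrary to the definition of $Z_1$. So either $t(G)>b(G)$, or $F$ is a largest $H$-free subgraph that is not $r$-partite. In both cases $G$ is not $H$-Simonovits.

Finally, pass to a subsequence on which $\lambda\mu\to a\in[0,\infty]$.

- If $a=\infty$, then $Z_1>0$ whp, so whp $G$ is not $H$-Simonovits.
- If $a<\infty$, then $\mu\to0$, so whp $Z_0^+=0$ and $Z_1^+=Z_1$. By Lemma 11, whp $G$ is $H$-Simonovits exactly when $Z_1=0$. This event has probability $e^{-a}+o(1)$.

In both cases the probability is $e^{-(1+\lambda)\mu}+o(1)$. ∎
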